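\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pmax}{\bar p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

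\begin{document}

\title[An FPTAS for mean-field spin glasses]{Deterministic polynomial-time counting for mean-field spin glasses up to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The partition function of a mean-field spin glass is known to admit deterministic approximations in quasi-polynomial time when its second moment is under control. We give a deterministic fully polynomial-time approximation scheme. It succeeds with high probability over the disorder for every Ising mixed $p$-spin model of finite degree without external field, at every temperature above the critical one. This includes the Sherrington--Kirkpatrick model for all $\beta<1$, as well as temperatures at which the second moment is exponentially large. The scheme combines models in which all but a few spins are Gaussian, and its analysis rests on a multiplicative bound for the mixed differences of these models. For relative errors $\varepsilon\ge\exp(-n^{\vartheta})$, where $n$ is the number of spins and $\vartheta>0$ is small, a variant has cost $n^{\cO(1)}\varepsilon^{-1-\eta}$ for any fixed $\eta>0$. For the Sherrington--Kirkpatrick model the cost is $n^{\cO(1)}\varepsilon^{-2/3-\eta}$. Both rates improve on the Monte Carlo rate $\varepsilon^{-2}$, and the exponents do not depend on the temperature.
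\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Mean-field spin glasses are a standard test case for average-case counting. Every spin interacts with all the others, and the absolute values of the couplings at one site have a sum that grows polynomially with the size of the system. High-temperature behaviour is therefore a result of cancellation, which the usual deterministic methods do not exploit. We study the Ising mixed $p$-spin model. Its Hamiltonian and partition function are
\begin{equation}\label{eq:model}
H(\sigma)=\sum_{p=2}^{\pmax}\frac{\gamma_p}{n^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^n g_{i_1\dots i_p}\,\sigma_{i_1}\cdots\sigma_{i_p},
\qquad
Z=\sum_{\sigma\in\{\pm1\}^n}e^{\beta H(\sigma)} .
\end{equation}
The $g_{i_1\dots i_p}$ are independent standard Gaussians, and $\gamma_2,\dots,\gamma_{\pmax}\ge0$ are fixed and not all zero. Given the disorder $g$ and $\varepsilon\in(0,1)$, the task is to compute $Z$ with relative error $\varepsilon$. A deterministic algorithm that does so at a cost polynomial in $n$ and $1/\varepsilon$ is called a fully polynomial-time approximation scheme (FPTAS).

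The cycle expansion of Aizenman, Lebowitz and Ruelle~\cite{ALR87} identifies the leading fluctuations of $\log Z$ in the Sherrington--Kirkpatrick (SK) model for $\beta<1$; see~\cite{BKL02} for pure $p$-spin models. Such limit theorems do not reach a prescribed accuracy at fixed $n$. Randomized algorithms can be based on sampling. For the SK model we mention the mixing results~\cite{EKZ22,AKV24} and the samplers in Wasserstein distance~\cite{AMS22,Ce24}. Averaging samples has a cost proportional to $\varepsilon^{-2}$. Moreover, for large $p$ the Gibbs measure shatters well above the critical temperature~\cite{GJK23}, and efficient sampling is not expected there.

On the deterministic side, Barvinok's interpolation method~\cite{B16} gives quasi-polynomial algorithms in zero-free regions. It was made polynomial on graphs of bounded degree in~\cite{PR17}, and recently for Ising models of unbounded degree in worst-case uniqueness regimes~\cite{YZ26}. These regimes do not contain~\eqref{eq:model}. The closest earlier work is that of Bencs, Huang, Lee, Liu and Regts~\cite{BHLLR25}. They locate the complex zeros of $Z$ and obtain deterministic quasi-polynomial algorithms, for both Ising and spherical spins, in the second moment regime. This leaves two questions: whether polynomial time is possible, and whether one can continue from the second moment threshold to the phase transition.

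We answer both questions affirmatively for Ising spins. Theorem~\ref{thm:fptas} gives an FPTAS at every inverse temperature below the critical one, and Theorem~\ref{thm:fast} shows that the dependence on $\varepsilon$ can be made better than that of Monte Carlo. The proof has two parts. First, $Z$ is close in $L^1$ to its Hermite truncation of degree $D=\cO(\log(n/\varepsilon))$, even when its second moment is exponentially large. Second, this truncation, which has $n^{\Theta(D)}$ terms, can be approximated at polynomial cost. The estimate behind the second part is Theorem~\ref{thm:weighted}.

Several ingredients come from elsewhere. The truncation is the low-degree likelihood ratio of~\cite{HS17,KWB19}, and its norm was compared with a restricted second moment in~\cite{BEHSWZ22}. Our overlap estimate uses planting at an exponential scale in the manner of~\cite{AC08}; Chen~\cite{Ch19} controls overlaps below the critical point by a different method. The lower tail bound follows an argument of Talagrand~\cite{T03}. Truncated sums of mixed differences underlie the combination technique~\cite{GSZ92} and multi-index Monte Carlo~\cite{HNT16}. Corrections to a Gaussian model by a few exact factors, or by higher cumulants, are used in approximate inference~\cite{OPW13}. Cumulant expansions have also been used to outperform sampling for wide random neural networks~\cite{WLWRHC26}.

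\subsection{Notation and mathematical preliminaries}\label{sec:notation}

Let $[n]=\{1,\dots,n\}$ and let $\cE$ be the disjoint union of the sets $[n]^p$, $2\le p\le\pmax$. For a tuple $e=(i_1,\dots,i_p)\in\cE$ and $x\in\R^n$, we write $|e|=p$ and $x_e=x_{i_1}\cdots x_{i_p}$. A tuple is \emph{long} if $|e|\ge3$. The law of $g=(g_e)_{e\in\cE}$ is $\PP$, and $\|\cdot\|_q$ is the norm of $L^q(\PP)$. With
\[
\xi(r)=\sum_p\gamma_p^2r^p,\qquad R(\sigma,\tau)=\frac{\sigma\cdot\tau}{n},
\]
we have $\E[H(\sigma)H(\tau)]=n\xi(R(\sigma,\tau))$. Brackets $\langle\cdot\rangle$ denote the average over independent samples $\sigma,\tau$ from the Gibbs measure. We write $\E_R$ for the average over independent uniform $\sigma,\tau$. The overlap is then a mean of $n$ independent signs, so
\begin{equation}\label{eq:signs}
\E_R[\one_{|R|>\delta}]\le2e^{-n\delta^2/2},\qquad
\E_R[e^{\lambda nR^2}]\le(1-2\lambda)^{-1/2},\quad 0\le\lambda<1/2 .
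\end{equation}

We use two standard Gaussian inequalities. If $F$ is $A$-Lipschitz, then~\cite{L01}
\begin{equation}\label{eq:conc}
\PP(|F-\E F|\ge t)\le2e^{-t^2/(2A^2)} .
\end{equation}
If $F$ is a polynomial of degree at most $D$, then~\cite[Chapter~5]{J97}
\begin{equation}\label{eq:hyper}
\|F\|_q\le(q-1)^{D/2}\|F\|_2,\qquad q\ge2 .
\end{equation}
The moments of a uniform sign and of a standard Gaussian are denoted by $\mu(d)$ and $\nu(d)$. Both vanish for odd $d$. For even $d$ we have $\mu(d)=1$ and $\nu(d)=(d-1)!!$, where $(-1)!!=1$.

For a formal power series $F$, the coefficient of $t^j$ is $[t^j]F$, and $[F]_{D}:=\sum_{j\le D}[t^j]F$. Expectations of formal series are taken coefficientwise.

Cost is the number of arithmetic operations, comparisons and evaluations of elementary functions on real numbers. Generic constants $c>0$ and $C<\infty$, and those hidden in $\cO(\cdot)$, may depend on $\xi$, $\beta$ and the parameters $K,\eta$ introduced below. They never depend on $n$ or $\varepsilon$, and the algorithms may use them. The symbol $C_0$ is reserved for exponents that depend only on $\pmax$, $K$ and $\eta$. We assume throughout that $n$ is large, since bounded $n$ can be handled by enumeration.

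Section~\ref{sec:method} describes the algorithms and states the main results. Section~\ref{sec:analysis} proves the error estimates, and Section~\ref{sec:conclusion} discusses what remains open. The cost estimates are in Appendix~\ref{sec:proofs}, and Appendix~\ref{sec:networks} contains a lemma on tensor networks.

\section{The combination method for mixed $p$-spin models}\label{sec:method}

Set $b_p=\beta^2\gamma_p^2$ and $w_e=(b_{|e|}n^{1-|e|})^{1/2}$. Since $\E Z=2^ne^{\beta^2n\xi(1)/2}$ is explicit, it suffices to approximate
\[
L=L_\beta:=\frac{Z}{\E Z}=2^{-n}\sum_\sigma\exp\Big(\sum_ew_eg_e\sigma_e-\frac12\sum_ew_e^2\Big).
\]
The critical inverse temperature is
\[
\beta_c:=\sup\big\{\beta\ge0:\ n^{-1}\E\log L_\beta\to0\text{ as }n\to\infty\big\}.
\]

\begin{assumption}\label{ass:main}
The inverse temperature satisfies $0<\beta<\beta_c$.
\end{assumption}

We fix $\beta_1>\beta$ with $n^{-1}\E\log L_{\beta_1}\to0$. Averaging over the long tuples inside the logarithm can only increase $\E\log L_{\beta_1}$, and the result is still nonpositive. Hence the same limit holds for the $2$-spin part alone, which is an SK model at inverse temperature $\sqrt2\gamma_2\beta_1$. The quenched free energy of the SK model is strictly below the annealed one at every inverse temperature greater than $1$~\cite{Co96}. Therefore $\sqrt2\gamma_2\beta_1\le1$, and
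\begin{equation}\label{eq:b2}
2b_2<1 .
\end{equation}

\begin{example}
The SK model has $\xi(r)=r^2/2$ and $\beta_c=1$~\cite{ALR87,Co96}. For the pure $p$-spin model $\xi(r)=r^p$, the diagonal terms give $\E L^2\ge2^{-n}e^{\beta^2n}$, so the second moment is exponentially large once $\beta^2>\log2$. On the other hand, $\beta_c^2\to2\log2$ as $p\to\infty$~\cite{T00}. Assumption~\ref{ass:main} is thus strictly weaker than a second moment condition.
\end{example}

\subsection{The Hermite truncation}

For $\alpha\in\N_0^{\cE}$, let $|\alpha|=\sum_e\alpha_e$ and $\alpha!=\prod_e\alpha_e!$. We regard $\alpha$ as a multiset of tuples. The \emph{degree} $d_i=d_i(\alpha)$ is the total number of occurrences of $i$ in these tuples. In terms of the monic Hermite polynomials $\mathrm{He}_j$, put
\[
h_\alpha=\frac1{\alpha!}\prod_ew_e^{\alpha_e}\mathrm{He}_{\alpha_e}(g_e),
\qquad
\|h_\alpha\|_2^2=\frac1{\alpha!}\prod_ew_e^{2\alpha_e}.
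\]
These functions are orthogonal, and their generating series is
\begin{equation}\label{eq:gen}
\exp\Big(t\sum_ew_eg_ex_e-\frac{t^2}2\sum_ew_e^2x_e^2\Big)=\sum_\alpha t^{|\alpha|}h_\alpha\prod_ix_i^{d_i}.
\end{equation}
Let $\cA_D$ be the set of $\alpha$ with $|\alpha|\le D$ and all degrees even. By~\eqref{eq:gen}, the orthogonal projection of $L$ onto the polynomials of degree at most $D$ is
\[
T_D=\sum_{\alpha\in\cA_D}h_\alpha .
\]

\begin{lemma}\label{lem:truncation}
Under Assumption~\ref{ass:main}, there are $\rho>1$ and $c>0$ such that
\begin{enumerate}[label=(\roman*)]
\item\label{it:trunc} $\E|L-T_D|\le C\rho^{-D/2}+Ce^{-cn}$ for all $D\le cn$, and
\item\label{it:tail} $\PP(\log L\le-t)\le Ce^{-ct^2}$ for all $t\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Section~\ref{sec:analysis}.
\end{proof}

\subsection{The combination method}

For $U\subset[n]$, let $x\in\R^n$ have independent coordinates, which are uniform signs on $U$ and standard Gaussians outside $U$. Let $\cE_U$ consist of all pairs in $[n]^2$, together with the long tuples whose entries all lie in $U$. Define
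\begin{equation}\label{eq:TU}
T_{D,U}=\Big[\E_x\exp\Big(t\sum_{e\in\cE_U}w_eg_ex_e-\frac{t^2}2\sum_{e\in\cE_U}w_e^2x_e^2\Big)\Big]_D .
\end{equation}
Then $T_{D,[n]}=T_D$. For small $U$, on the other hand, \eqref{eq:TU} is essentially a short sum of Gaussian integrals. The mixed differences and the combination estimator are
\[
\Delta_U=\sum_{V\subset U}(-1)^{|U\setminus V|}T_{D,V},
\qquad
\widehat L_{D,k}=\sum_{|U|\le k}\Delta_U .
\]
M\"obius inversion gives $\widehat L_{D,n}=T_D$. From now on we write
\[
\ell=\pmax D,\qquad C_*=\frac12+\sum_{p\ge3}b_p,\qquad
\chi=\begin{cases}1&\text{if $\gamma_p=0$ for all $p\ge3$,}\\ 6&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:combination}
Let Assumption~\ref{ass:main} hold, and let $1\le D\le n$, $m\ge1$ and $k=\chi m\le n$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:comb-error} If $\theta\in(0,1]$ and $4^\chi\ell\le\theta n$, then
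\[
\|T_D-\widehat L_{D,k}\|_2^2\le Ce^{C_*\ell\sqrt\theta}\Big(\frac{4^\chi\ell}{\theta n}\Big)^m .
\]
\item\label{it:comb-cost} The estimator $\widehat L_{D,k}$ can be computed at cost $\cO(n^{C_0}(2en/k)^k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Section~\ref{sec:analysis} for~\ref{it:comb-error} and Appendix~\ref{sec:proofs} for~\ref{it:comb-cost}.
\end{proof}

\subsection{The cumulant method}

At moderate accuracy one can avoid enumerating the sets $U$. Write $\log\cosh u=\sum_d\kappa_du^d/d!$. For a formal variable $\zeta$, define polynomials $\mu_\zeta(d)$ by
\begin{equation}\label{eq:muzeta}
\sum_{d\ge0}\mu_\zeta(d)\frac{u^d}{d!}=\exp\Big(\frac{u^2}2+\sum_{d\ge4}\zeta^{d-2}\kappa_d\frac{u^d}{d!}\Big),
\end{equation}
so that $\mu_0=\nu$ and $\mu_1=\mu$. Set
\begin{equation}\label{eq:Tzeta}
T_D(\zeta)=\sum_{\alpha\in\cA_D}h_\alpha\,\zeta^{\sum_e(|e|-2)\alpha_e}\prod_i\mu_\zeta(d_i),
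\qquad
\widetilde L_{D,m}=\sum_{j\le2m}[\zeta^j]T_D(\zeta).
\end{equation}
Note that $T_D(1)=T_D$. Let $\lambda_*=1/3$ if $\chi=1$, and $\lambda_*=1/2$ otherwise.

\begin{lemma}\label{lem:cumulant}
Let Assumption~\ref{ass:main} hold, and let $D\ge1$, $\ell^{11}\le n$ and $1\le m\le n$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:cum-error} We have $\|T_D-\widetilde L_{D,m}\|_2^2\le C(\ell^{11}/n)^m$.
\item\label{it:cum-cost} For every $\eta\in(0,1)$, the estimator $\widetilde L_{D,m}$ can be computed at cost at most $(Cm)^{5m}n^{(\lambda_*+\eta)m+C_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Section~\ref{sec:analysis} for~\ref{it:cum-error} and Appendix~\ref{sec:proofs} for~\ref{it:cum-cost}.
\end{proof}

Balancing the parameters in the three lemmas relates the cost to the mean absolute error.

\begin{corollary}[Cost versus absolute error]\label{cor:cost}
Let Assumption~\ref{ass:main} hold and let $\eta\in(0,1)$. There are $c_1>0$ and $\vartheta_1>0$, the latter depending only on $\eta$, with the following property. For $u\le1/n$, one can deterministically compute an estimator $\widehat L$ with $\E|L-\widehat L|\le Cu$
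\begin{enumerate}[label=(\roman*)]
\item\label{it:cor1} at cost $\cO(n^{C_0}u^{-2\chi-\eta})$ if $u\ge e^{-c_1n}$, and
\item\label{it:cor2} at cost $\cO(n^{C_0}u^{-2\lambda_*-\eta})$ if $u\ge\exp(-n^{\vartheta_1})$.
\end{enumerate}
\end{corollary}
\begin{proof}
See Appendix~\ref{sec:proofs}.
\end{proof}

The two main theorems follow.

\begin{theorem}\label{thm:fptas}
Let Assumption~\ref{ass:main} hold, and fix $K\ge1$ and $\eta\in(0,1)$. There is a deterministic algorithm that maps $(g,\varepsilon)$ to a number $\widehat Z_\varepsilon$ such that
\begin{equation}\label{eq:success}
\PP\big(|\widehat Z_\varepsilon-Z|\le\varepsilon Z\text{ for all }\varepsilon\in(0,1)\big)\ge1-Cn^{-K}.
\end{equation}
On every input its cost is at most $(2n/\varepsilon)^C$. For $\varepsilon\ge e^{-cn}$ the cost is $\cO(n^{C_0}\varepsilon^{-2\chi-\eta})$.
\end{theorem}

\begin{proof}
Let $\eta'\in(0,1)$ be small and apply Corollary~\ref{cor:cost} with $\eta'$ in place of $\eta$. Given $\varepsilon$, put
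\[
j=\lceil\log_2(1/\varepsilon)\rceil,\qquad u_j=n^{-K-1}2^{-(1+\eta')j}.
\]
If $u_j\ge e^{-c_1n}$, let $\widehat L_j$ be the estimator of Corollary~\ref{cor:cost}\ref{it:cor1} with $u=u_j$. Otherwise compute $\widehat L_j=L$ by enumeration, at cost $\cO(n^{C_0}2^n)=\cO(n^{C_0}u_j^{-1/c_1})$. The output is $\widehat Z_\varepsilon=\widehat L_j\,\E Z$. The cost is polynomial in both cases. The first case applies whenever $\varepsilon\ge e^{-c_1n/4}$, and it gives the stated exponent if $\eta'$ is small enough in terms of $\eta$.

By Markov's inequality,
\[
\PP\big(|L-\widehat L_j|>2^{-j}/n\text{ for some }j\ge1\big)\le C\sum_{j\ge1}n^{-K}2^{-\eta'j}\le Cn^{-K}.
\]
Lemma~\ref{lem:truncation}\ref{it:tail} gives $\PP(L<1/n)\le Cn^{-K}$. Outside these two events, $|L-\widehat L_j|\le2^{-j}L$ for every $j$. This proves~\eqref{eq:success}.
\end{proof}

\begin{theorem}\label{thm:fast}
In Theorem~\ref{thm:fptas}, the algorithm can be chosen so that, in addition, its cost for $\varepsilon\ge\exp(-n^\vartheta)$ is
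\[
\begin{cases}
\cO(n^{C_0}\varepsilon^{-2/3-\eta})&\text{for the SK model,}\\
\cO(n^{C_0}\varepsilon^{-1-\eta})&\text{for every mixture.}
\end{cases}
\]
Here $\vartheta>0$ depends only on $\eta$.
\end{theorem}

\begin{proof}
In the preceding proof, use Corollary~\ref{cor:cost}\ref{it:cor2} whenever $u_j\ge\exp(-n^{\vartheta_1})$. For large $n$, this covers all $\varepsilon\ge\exp(-n^{\vartheta_1/2})$.
\end{proof}

\begin{remark}
The exponents in Theorem~\ref{thm:fast}, and in the last sentence of Theorem~\ref{thm:fptas}, do not depend on $\beta$. The distance to $\beta_c$ affects only the constants and the accuracy $e^{-cn}$ at which the algorithm switches to enumeration. The guarantee holds for typical disorder, and the algorithm does not certify that a given $g$ is typical.
\end{remark}

\section{Convergence analysis}\label{sec:analysis}

We first bound the errors of the two estimators. Both are governed by the \emph{excess} of $\alpha\in\cA_D$,
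\begin{equation}\label{eq:excess}
X(\alpha)=\sum_{i:\,d_i>0}\Big(\frac{d_i}2-1\Big)+\sum_e\Big(\frac{|e|}2-1\Big)\alpha_e .
\end{equation}
It is nonnegative, and it vanishes exactly when $\alpha$ is a disjoint union of cycles of pairs. The next theorem shows that each unit of excess contributes a factor of order $\ell/n$. This remains true when the spins are given the larger Gaussian moments.

\begin{theorem}\label{thm:weighted}
Suppose that $2b_2<1$. For $D\ge1$, $\theta\in(0,1]$ and $\Lambda=\theta n/\ell$,
\[
\sum_{\alpha\in\cA_D}\Lambda^{X(\alpha)}\|h_\alpha\|_2^2\prod_i\nu(d_i)^2\le\frac{e^{C_*\ell\sqrt\theta}}{1-2b_2}.
\]
\end{theorem}

\begin{proof}
Fix the number $j_p$ of tuples of each length $p$ in $\alpha$. As all degrees are even, $\sum_ppj_p=2h$ for an integer $h$, and $2h\le\ell$. Listing the tuples of each length in some order and concatenating them produces a word in $[n]^{2h}$. Each $\alpha$ corresponds to $\prod_pj_p!/\alpha!$ words. The part of the sum with the given $(j_p)$ is therefore
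\begin{equation}\label{eq:words}
\prod_p\frac{(b_pn^{1-p})^{j_p}}{j_p!}\sum_{\text{words}}\Lambda^{X}\prod_i\nu(d_i)^2 ,
\end{equation}
where every letter occurs an even number of times. If a word has $v=h-r$ distinct letters, then $X=r+\sum_p(p/2-1)j_p$.

For $j\ge1$ we have $\nu(2j)^2/(2j)!=(2j-1)!!/(2j)!!\le1/2$. Hence, for $h\ge1$, the sum of $\prod_i\nu(d_i)^2$ over the words with $v$ distinct letters is
\[
\binom nv(2h)!\,[z^{h}]\Big(\sum_{j\ge1}\frac{\nu(2j)^2}{(2j)!}z^j\Big)^v
\le\frac{n^v}{v!}\,(2h)!\,2^{-v}\binom{h-1}{r}.
\]
We use $(2h)!=2^hh!\,(2h-1)!!$, $h!/v!\le h^r$ and $\binom{h-1}r\le h^r/r!$ to bound this by
\[
(2h-1)!!\;n^h\,\frac{1}{r!}\Big(\frac{2h^2}{n}\Big)^r
\le(2h-1)!!\;n^h\,\frac1{r!}\Big(\frac{\ell^2}{2n}\Big)^r .
\]
The last bound also holds for $h=r=0$. Multiplying by $\Lambda^r$ and summing over $r$ gives at most $(2h-1)!!\,n^he^{\ell\theta/2}$. Next,
\[
(2h-1)!!\le(2j_2-1)!!\,\ell^{\,h-j_2}\le2^{j_2}j_2!\prod_{p\ge3}\ell^{pj_p/2},
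\qquad n^h=\prod_pn^{pj_p/2}.
\]
Since $\Lambda\ell/n=\theta$, it follows that~\eqref{eq:words} is at most
\[
e^{\ell\theta/2}\,(2b_2)^{j_2}\prod_{p\ge3}\frac{(b_p\ell\,\theta^{p/2-1})^{j_p}}{j_p!}.
\]
We sum over all $(j_p)$ and use $\theta\le\sqrt\theta$ and $\theta^{p/2-1}\le\sqrt\theta$ for $p\ge3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:combination}\ref{it:comb-error}]
For $\alpha\in\cA_D$, let $\nu_i=0$ if $i$ occurs in a long tuple of $\alpha$, and let $\nu_i=\nu(d_i)$ otherwise. Apply~\eqref{eq:gen} with the weights outside $\cE_U$ set to zero. This gives
\[
T_{D,U}=\sum_{\alpha\in\cA_D}h_\alpha\prod_{i\notin U}\nu_i ,
\qquad\text{and hence}\qquad
\Delta_U=\sum_{\alpha\in\cA_D}h_\alpha\prod_{i\in U}(1-\nu_i)\prod_{i\notin U}\nu_i .
\]
Let $\core(\alpha)$ be the set of $i$ that have $d_i\ge4$ or occur in a long tuple. Outside the core we have $\nu_i=1$, because $\nu(0)=\nu(2)=1$. So $h_\alpha$ contributes to $\Delta_U$ only if $U\subset\core(\alpha)$. On the core, $|1-\nu_i|+\nu_i\le2\nu(d_i)$. Thus the coefficient of $h_\alpha$ in $T_D-\widehat L_{D,k}=\sum_{|U|>k}\Delta_U$ has absolute value at most
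\[
\one_{|\core(\alpha)|>k}\;2^{|\core(\alpha)|}\prod_i\nu(d_i).
\]

An index of degree at least $4$ contributes at least $1$ to~\eqref{eq:excess}. A long tuple of length $p$ contains at most $p\le6(p/2-1)$ indices. Therefore $|\core(\alpha)|\le\chi X(\alpha)$ whenever $h_\alpha\ne0$. With $\Lambda=\theta n/\ell\ge4^\chi$, we obtain
\[
\one_{|\core(\alpha)|>\chi m}\,4^{|\core(\alpha)|}\le\one_{X(\alpha)>m}\,4^{\chi X(\alpha)}\le(4^\chi/\Lambda)^m\Lambda^{X(\alpha)} .
\]
Orthogonality, \eqref{eq:b2} and Theorem~\ref{thm:weighted} complete the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cumulant}\ref{it:cum-error}]
For even $d\ge2$, the polynomial $\mu_\zeta(d)$ has degree at most $d-2$ in $\zeta$. So the coefficient of $h_\alpha$ in $T_D(\zeta)$ has degree at most $2X(\alpha)$, and the truncation in~\eqref{eq:Tzeta} leaves it unchanged unless $X(\alpha)>m$.

Since $\log\cos u=\log\cosh(\mathrm iu)$ and $-\log\cos u$ has nonnegative Taylor coefficients, we have $\sum_d|\kappa_d|u^d/d!=-\log\cos u$. By~\eqref{eq:muzeta}, the absolute values of the coefficients of $\mu_\zeta(d)$ sum to at most $d!\,[u^d]\sec u$. This number counts alternating permutations, so it is at most $d!$. It equals $1$ for $d\in\{0,2\}$, and for $4\le d\le\ell$ it is at most $\ell^{d}\le\ell^{4(d/2-1)}$. Consequently, the coefficient of $h_\alpha$ in $T_D-\widetilde L_{D,m}$ has absolute value at most $\one_{X(\alpha)>m}\,\ell^{4X(\alpha)}$.

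Take $\theta=\ell^{-2}$, so that $\Lambda=n/\ell^3\ge\ell^8$. The square of the last bound is at most $(\ell^8/\Lambda)^m\Lambda^{X(\alpha)}$. The claim follows from Theorem~\ref{thm:weighted}, since $\nu(d_i)\ge1$ and $\ell\sqrt\theta=1$.
\end{proof}

It remains to prove Lemma~\ref{lem:truncation}. Large overlaps may dominate $\E L^2$. We show that they are nevertheless exponentially rare under the size-biased law of the disorder.

\begin{lemma}\label{lem:overlap}
Let Assumption~\ref{ass:main} hold, fix $\delta\in(0,1)$, and set $\varphi=\langle\one_{|R|>\delta}\rangle$. There is $c_0>0$ such that $\E[L\varphi]\le Ce^{-2c_0n}$.
\end{lemma}

\begin{proof}
Write $H(\sigma)=a_\sigma\cdot g$ with $a_\sigma\in\R^{\cE}$, so that $|a_\sigma|^2=n\xi(1)$. The probability measure $\Q_\beta=L_\beta\PP$ is the law of $\beta a_{\sigma^*}+\tilde g$, where $\sigma^*$ is uniform and $\tilde g$ is an independent standard Gaussian vector. By Bayes' formula, the conditional law of $\sigma^*$ given this sum is the Gibbs measure.

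\emph{Step 1: the likelihood ratio at $\beta_1$ is subexponential.} The function $F=\log L_{\beta_1}$ is Lipschitz with constant $\beta_1\sqrt{n\xi(1)}$. It is invariant under $g_e\mapsto\sigma^*_eg_e$, so its conditional law given $\sigma^*$ does not depend on $\sigma^*$. Hence~\eqref{eq:conc} also holds under $\Q_{\beta_1}$:
\[
\Q_{\beta_1}(|F-M_n|\ge t)\le2e^{-t^2/(Cn)},\qquad M_n:=\int F\,\mathrm d\Q_{\beta_1}.
\]
Put $t_n=|\E F|+n^{2/3}$, which is $o(n)$ by the choice of $\beta_1$. By~\eqref{eq:conc} we have $\PP(|F|\le t_n)\ge1/2$, and so $\Q_{\beta_1}(|F|\le t_n)\ge e^{-t_n}/2$. Comparing the two bounds yields $|M_n|\le t_n+\sqrt{Cn(t_n+\log4)}=o(n)$. Thus, for each fixed $\lambda>0$ and large $n$,
\begin{equation}\label{eq:planted-tail}
\Q_{\beta_1}(F>\lambda n)\le2e^{-\lambda^2n/(4C)} .
\end{equation}

\emph{Step 2: a test with independent data.} Let $s=(\beta_1^2-\beta^2)^{1/2}$. We consider two laws for a triple $(g,g',\tau)$. Under $\PP'$, the vectors $g$ and $g'$ are independent standard Gaussians. Under $\Q'$,
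\[
g=\beta a_{\sigma^*}+\tilde g,\qquad g'=sa_{\sigma^*}+\tilde g',
\]
with independent standard noises. In both cases $\tau$ is drawn, with fresh randomness, from the Gibbs measure with disorder $g$ at inverse temperature $\beta$. The density of $\Q'$ with respect to $\PP'$ is $L_{\beta_1}(g'')$, where $g''=(\beta g+sg')/\beta_1$. Under $\Q'$, the vector $g''$ has law $\Q_{\beta_1}$. Moreover, $\sigma^*$ and $\tau$ are then independent Gibbs samples given $g$, so
\[
\E[L\varphi]=\Q'(|R(\sigma^*,\tau)|>\delta).
\]

Choose $p$ with $\gamma_p>0$, and define
\[
Y=\sum_{e\in[n]^p}(a_\tau)_e\,g'_e,\qquad B=\{|Y|\ge sn\gamma_p^2\delta^p/2\},\qquad\lambda=s^2\gamma_p^2\delta^{2p}/16 .
\]
Under $\PP'$, the variable $Y$ is a centred Gaussian with variance $n\gamma_p^2$. Hence $\PP'(B)\le2e^{-2\lambda n}$. Under $\Q'$, and given $(\sigma^*,g,\tau)$, it is Gaussian with mean $sn\gamma_p^2R(\sigma^*,\tau)^p$. Hence $\Q'(B)\ge\frac12\E[L\varphi]$. Finally,
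\[
\Q'(B)\le e^{\lambda n}\PP'(B)+\Q_{\beta_1}(F>\lambda n),
\]
which is exponentially small by~\eqref{eq:planted-tail}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:truncation}]
By~\eqref{eq:b2}, we can fix $\rho>1$, $\delta\in(0,1)$ and $\lambda<1/2$ such that $\rho\beta^2\xi(r)\le\lambda r^2$ for $0\le r\le\delta$. Write $y=\beta^2n\xi(R)$. Since $|\xi(R)|\le\xi(|R|)$, the bound~\eqref{eq:signs} gives
\begin{equation}\label{eq:near}
\E_R\big[(1+nR^2)e^{\rho|y|}\one_{|R|\le\delta}\big]\le C .
\end{equation}
Take $\varphi$ and $c_0$ from Lemma~\ref{lem:overlap}, and set $\cG=\{\varphi\le e^{-c_0n}\}$ and $L'=L\one_{\cG}$. Markov's inequality under $\Q_\beta$ gives
\begin{equation}\label{eq:bad}
\E[L\one_{\cG^c}]\le Ce^{-c_0n}.
\end{equation}
For every function $f$ of the overlap, Gaussian integration shows that
\begin{equation}\label{eq:two-replica}
\E[L^2\langle f(R)\rangle]=\E_R[e^yf(R)] .
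\end{equation}
In particular, $\E[L^2(1-\varphi)]=A:=\E_R[e^y\one_{|R|\le\delta}]\le C$. Therefore
\begin{equation}\label{eq:second}
\|L'\|_2^2\le\frac{A}{1-e^{-c_0n}}\le A+Ce^{-c_0n}.
\end{equation}

\emph{Proof of~\ref{it:trunc}.} The multinomial theorem and $\sum_ew_e^2\sigma_e\tau_e=y$ give
\[
\|T_D\|_2^2=\E_R\sum_{j\le D}\frac{y^j}{j!}.
\]
Fix $\omega\in(0,1)$ with $\omega\beta^2\xi(1)\le\min(c_0/2,\delta^2/4)$. Then take $c$ so small that $D\le cn$ implies
\[
(1+2/\omega)^D\le e^{\min(c_0,\delta^2)n/8}.
\]
On $\{|R|\le\delta\}$ we use $|e^y-\sum_{j\le D}y^j/j!|\le\rho^{-D}e^{\rho|y|}$. On the complement we use $\sum_{j\le D}|y|^j/j!\le\omega^{-D}e^{\omega\beta^2n\xi(1)}$. Together with~\eqref{eq:signs} and~\eqref{eq:near}, these give
\begin{equation}\label{eq:norm}
\big|\|T_D\|_2^2-A\big|\le C\rho^{-D}+2e^{-n\delta^2/8}.
\end{equation}
In particular, $\|T_D\|_2\le C$.

Since $T_D$ is an orthogonal projection of $L$, we have $\E[LT_D]=\|T_D\|_2^2$. Hence
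\begin{equation}\label{eq:pythagoras}
\|L'-T_D\|_2^2=\|L'\|_2^2-\|T_D\|_2^2+2\E[LT_D\one_{\cG^c}].
\end{equation}
Minkowski's inequality applied to the average over $\sigma$ gives $\|L\|_{1+\omega}\le e^{\omega\beta^2n\xi(1)/2}$. By H\"older's inequality and~\eqref{eq:hyper},
\[
\E[LT_D^2]\le\|L\|_{1+\omega}\|T_D\|_{2+2/\omega}^2\le Ce^{c_0n/4}(1+2/\omega)^D\le Ce^{c_0n/2}.
\]
The Cauchy--Schwarz inequality and~\eqref{eq:bad} now bound the last term in~\eqref{eq:pythagoras} by $Ce^{-c_0n/4}$. Inserting~\eqref{eq:second} and~\eqref{eq:norm}, we find
\[
\|L'-T_D\|_2^2\le C\rho^{-D}+Ce^{-\min(c_0,\delta^2)n/8}.
\]
The claim follows from $\E|L-T_D|\le\E[L\one_{\cG^c}]+\|L'-T_D\|_2$, after decreasing $c$.

\emph{Proof of~\ref{it:tail}.} By~\eqref{eq:bad} and~\eqref{eq:second}, we have $\E L'\ge3/4$ and $\|L'\|_2\le C$. The Paley--Zygmund inequality gives $\PP(L'\ge1/2)\ge2q$ for a constant $q>0$. The variable $N=L^2\langle nR^2\one_{|R|\le\delta}\rangle$ has bounded expectation by~\eqref{eq:near} and~\eqref{eq:two-replica}. So, for a large constant $C'$, the set $S=\{L'\ge1/2,\ N\le C'\}$ has probability at least $q$. On $S$,
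\[
|\nabla_g\log L|^2=\beta^2n\langle\xi(R)\rangle\le\beta^2\xi(1)\langle nR^2\rangle\le\beta^2\xi(1)\big(4C'+ne^{-c_0n}\big)\le C .
\]
As $\log L$ is convex in $g$, it follows that $\log L(g)\ge-\log2-C\dist(g,S)$ for all $g$. The distance is $1$-Lipschitz and vanishes with probability at least $q$. By~\eqref{eq:conc}, its mean is at most $\sqrt{2\log(2/q)}$. A second application of~\eqref{eq:conc} proves the tail bound.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For typical disorder, the partition function of an Ising mixed $p$-spin model without external field has a deterministic FPTAS at every $\beta<\beta_c$. Neither a zero-free region nor a sampler is needed, and the second moment threshold is not an obstruction. Over a wide range of accuracies, the cost grows more slowly in $1/\varepsilon$ than that of Monte Carlo averaging. The results are asymptotic. We have not optimized the power of $n$ or tested the methods numerically.

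The argument does not cover $\beta\ge\beta_c$ or spherical spins. It also does not cover a fixed nonzero external field. In that case $Z/\E Z$ is typically exponentially small, and one would presumably have to expand around a solution of the TAP equations. Finally, we do not know whether the exponents $2/3$ and $1$ in Theorem~\ref{thm:fast} are optimal.

\begin{thebibliography}{99}

\bibitem{AC08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{Proc. FOCS}, 2008.

\bibitem{ALR87} M.~Aizenman, J.~L. Lebowitz, and D.~Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. \emph{Comm. Math. Phys.}, 112, 1987.

\bibitem{AKV24} N.~Anari, F.~Koehler, and T.-D. Vuong. Trickle-down in localization schemes and applications. In \emph{Proc. STOC}, 2024.

\bibitem{BEHSWZ22} A.~S. Bandeira, A.~El~Alaoui, S.~B. Hopkins, T.~Schramm, A.~S. Wein, and I.~Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. In \emph{Proc. NeurIPS}, 2022.

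\bibitem{B16} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{BHLLR25} F.~Bencs, B.~Huang, D.~Z. Lee, K.~Liu, and G.~Regts. On zeros and algorithms for disordered systems: mean-field spin glasses. arXiv:2507.15616, 2025.

\bibitem{BKL02} A.~Bovier, I.~Kurkova, and M.~L\"owe. Fluctuations of the free energy in the REM and the $p$-spin SK models. \emph{Ann. Probab.}, 30, 2002.

\bibitem{Ce24} M.~Celentano. Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. \emph{Ann. Probab.}, 52, 2024.

\bibitem{Ch19} W.-K. Chen. Phase transition in the spiked random tensor with Rademacher prior. \emph{Ann. Statist.}, 47, 2019.

\bibitem{Co96} F.~Comets. A spherical bound for the Sherrington--Kirkpatrick model. \emph{Ast\'erisque}, 236, 1996.

\bibitem{AMS22} A.~El~Alaoui, A.~Montanari, and M.~Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. In \emph{Proc. FOCS}, 2022.

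\bibitem{EKZ22} R.~Eldan, F.~Koehler, and O.~Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields}, 182, 2022.

\bibitem{FH06} F.~V. Fomin and K.~H{\o}ie. Pathwidth of cubic graphs and exact algorithms. \emph{Inform. Process. Lett.}, 97, 2006.

\bibitem{GJK23} D.~Gamarnik, A.~Jagannath, and E.~C. K{\i}z{\i}lda\u{g}. Shattering in the Ising pure $p$-spin model. arXiv:2307.07461, 2023.

\bibitem{GSZ92} M.~Griebel, M.~Schneider, and C.~Zenger. A combination technique for the solution of sparse grid problems. In \emph{Iterative Methods in Linear Algebra}. North-Holland, 1992.

\bibitem{HNT16} A.-L. Haji-Ali, F.~Nobile, and R.~Tempone. Multi-index Monte Carlo: when sparsity meets sampling. \emph{Numer. Math.}, 132, 2016.

\bibitem{HS17} S.~B. Hopkins and D.~Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. In \emph{Proc. FOCS}, 2017.

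\bibitem{J97} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{KWB19} D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.

\bibitem{L01} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{OPW13} M.~Opper, U.~Paquet, and O.~Winther. Perturbative corrections for approximate inference in Gaussian latent variable models. \emph{J. Mach. Learn. Res.}, 14, 2013.

\bibitem{PR17} V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.}, 46, 2017.

\bibitem{T00} M.~Talagrand. Rigorous low-temperature results for the mean field $p$-spins interaction model. \emph{Probab. Theory Related Fields}, 117, 2000.

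\bibitem{T03} M.~Talagrand. \emph{Spin Glasses: A Challenge for Mathematicians}. Springer, 2003.

\bibitem{WLWRHC26} W.~Wu, V.~Lecomte, M.~Winer, G.~Robinson, J.~Hilton, and P.~Christiano. Estimating the expected output of wide random MLPs more efficiently than sampling. Preprint, 2026.

\bibitem{YZ26} Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741, 2026.

\end{thebibliography}

\appendix

\section{Proofs in Section~\ref{sec:method}}\label{sec:proofs}

Let $W$ be the symmetric matrix with $x^\top Wx=\sum_{e\in[n]^2}w_eg_ex_e$. For $p\ge3$, let $H_p(x)=\sum_{e\in[n]^p}w_eg_ex_e$. Both cost estimates use the identities
\begin{equation}\label{eq:radial}
\sum_{e\in[n]^p}w_e^2x_e^2=b_pn^{1-p}|x|^{2p},\qquad|x|^{2j}=j!\,[s^j]e^{s|x|^2}.
\end{equation}
They reduce the variance term in~\eqref{eq:gen} to a quadratic exponent. We set $M=sI+tW$ and compute with power series truncated at degree $\ell$ in $s$ and degree $D$ in $t$. A product of such series costs $\cO(n^{C_0})$ operations, and so does the exponential of a series without constant term. The same holds for
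\begin{equation}\label{eq:neumann}
(I-2M)^{-1}=\sum_{j\ge0}(2M)^j,\qquad
\det(I-2M)^{-1/2}=\exp\Big(\sum_{j\ge1}\frac{\tr(2M)^j}{2j}\Big),
\end{equation}
and for the corresponding expressions in a principal submatrix of $M$.

\begin{proof}[Proof of Lemma~\ref{lem:combination}\ref{it:comb-cost}]
Collecting terms gives
\[
\widehat L_{D,k}=\sum_{|U|\le k}T_{D,U}\sum_{j=0}^{k-|U|}(-1)^j\binom{n-|U|}{j}.
\]
Fix $U$ and the signs $\sigma\in\{\pm1\}^U$ in~\eqref{eq:TU}. The long tuples then contribute a factor that does not involve the Gaussian coordinates and is computable at cost $\cO(n^{C_0})$. The pairs contribute
\[
\exp\big(t\,x^\top Wx\big)\exp\big(-t^2b_2|x|^4/(2n)\big).
\]
Modulo $t^{D+1}$, the second factor is a polynomial of degree at most $D$ in $|x|^2$. By~\eqref{eq:radial}, it therefore suffices to compute the Gaussian average of $e^{x^\top Mx}$. Split $M$ into blocks, with index $1$ for $U$ and index $2$ for its complement. The average equals
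\[
\det(I-2M_{22})^{-1/2}\exp\big(\sigma^\top M_{11}\sigma+2\sigma^\top M_{12}(I-2M_{22})^{-1}M_{21}\sigma\big).
\]
This identity holds for small real $s,t$, and hence for formal series. By~\eqref{eq:neumann}, its evaluation costs $\cO(n^{C_0})$. The number of pairs $(U,\sigma)$ is $\sum_{j\le k}\binom nj2^j\le(2en/k)^k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cumulant}\ref{it:cum-cost}]
Let $\cM_\zeta$ be the linear functional on polynomials in $x$ given by $\cM_\zeta(\prod_ix_i^{d_i})=\prod_i\mu_\zeta(d_i)$. Replacing $w_e$ by $\zeta^{|e|-2}w_e$ in~\eqref{eq:gen} shows that
\[
T_D(\zeta)=\Big[\cM_\zeta\exp\Big(t\,x^\top Wx+t\sum_{p\ge3}\zeta^{p-2}H_p(x)-\frac{t^2}2\sum_{p\ge2}\zeta^{2p-4}b_pn^{1-p}|x|^{2p}\Big)\Big]_D .
\]
Modulo $t^{D+1}$, the exponential of the last sum is a polynomial of degree at most $\ell$ in $|x|^2$. By~\eqref{eq:radial}, it suffices to compute, modulo $\zeta^{2m+1}$, the truncated series
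\[
\Phi=\cM_\zeta\exp\Big(x^\top Mx+t\sum_{p\ge3}\zeta^{p-2}H_p(x)\Big).
\]

Let $z$ be a standard Gaussian vector in $\R^n$. By~\eqref{eq:muzeta},
\[
\cM_\zeta f=\exp\Big(\sum_{d\ge4}\frac{\zeta^{d-2}\kappa_d}{d!}\sum_i\partial_{u_i}^d\Big)\E_zf(z+u)\Big|_{u=0}.
\]
With $G=(I-2M)^{-1}$, completing the square gives
\[
\E_z\exp\big((z+u)^\top M(z+u)+v^\top(z+u)\big)=\det(I-2M)^{-1/2}e^{Q(u,v)},
\]
where $Q(u,v)=\frac12u^\top(G-I)u+v^\top Gu+\frac12v^\top Gv$. Consequently,
\[
\Phi=\det(I-2M)^{-1/2}\exp\Big(\sum_{d\ge4}\frac{\zeta^{d-2}\kappa_d}{d!}\sum_i\partial_{u_i}^d+t\sum_{p\ge3}\zeta^{p-2}H_p(\partial_v)\Big)e^{Q(u,v)}\Big|_{u=v=0}.
\]

We expand the exponential of the differential operator and apply Wick's formula. The result is a linear combination, with explicit coefficients, of values of tensor networks in the sense of Appendix~\ref{sec:networks}. A term $\sum_i\partial_{u_i}^d$ gives a diagonal node of degree $d$. A term $H_p(\partial_v)$ gives a node of degree $p$ that carries $(w_eg_e)_{e\in[n]^p}$. The legs of the nodes are paired in all possible ways. An edge carries $G-I$ if both its ends are diagonal nodes, and $G$ otherwise.

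A network has the power $\zeta^{\sum(\deg-2)}$, where the sum is over its nodes. So we need only the networks with $\sum(\deg-2)\le2m$. These have at most $2m$ nodes and $6m$ legs. There are at most $C^m$ ordered lists of node types and at most $(6m)^{3m}$ pairings for each list.

Finally, replace each diagonal node of degree $d$ by a path of $d-2$ diagonal nodes of degree $3$, joined by edges that carry the identity matrix. This changes neither the value nor $\sum(\deg-2)$. If $\chi=1$, all nodes are now diagonal and of degree $3$. Applying Lemma~\ref{lem:network} to each network, over the ring of truncated series in $s$ and $t$, gives the stated cost.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
It suffices to prove the bounds with $\eta$ replaced by an absolute constant times $\eta$. Put
\[
y=\log(1/u)\ge\log n,\qquad D=\lceil\max(1,2/\log\rho)\,y\rceil .
\]
Then $y\le\ell\le C_1y$ for a constant $C_1$. If $y\le c_1n$ with $c_1$ small, Lemma~\ref{lem:truncation}\ref{it:trunc} gives $\E|L-T_D|\le Cu$.

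For~\ref{it:cor1}, fix $\theta\in(0,1]$ with $C_*C_1\sqrt\theta\le\eta$, and set
\[
S=\frac ny,\qquad A=\frac{\theta n}{4^\chi\ell}.
\]
Then $\theta S/(4^\chi C_1)\le A\le S$ and $S\ge1/c_1$. By decreasing $c_1$, we may assume that $A\ge e$ and $2eS\log S\le A^{1+\eta}$. Choose
\[
m=\Big\lceil\frac{(2+\eta)y}{\log A}\Big\rceil,\qquad k=\chi m .
\]
We have $k\le24y\le n$ for small $c_1$. Lemma~\ref{lem:combination}\ref{it:comb-error} gives
\[
\|T_D-\widehat L_{D,k}\|_2^2\le Ce^{\eta y}A^{-m}\le Cu^2 .
\]
Since $n/k\le S\log S$ and $A\le n$,
\[
(2en/k)^k\le A^{(1+\eta)k}\le n^{2\chi}u^{-\chi(2+\eta)(1+\eta)} .
\]
The cost bound follows from Lemma~\ref{lem:combination}\ref{it:comb-cost}.

For~\ref{it:cor2}, let $\vartheta_1=\eta/44$ and suppose that $y\le n^{\vartheta_1}$. For large $n$ we have $\ell\le n^{2\vartheta_1}$, and so $\ell^{11}/n\le n^{-(1-\eta/2)}$. Choose
\[
m=\Big\lceil\frac{2y}{(1-\eta/2)\log n}\Big\rceil .
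\]
Lemma~\ref{lem:cumulant}\ref{it:cum-error} gives $\|T_D-\widetilde L_{D,m}\|_2^2\le Cu^2$. For large $n$ we also have $m\le n^{\vartheta_1}$, and hence $(Cm)^{5m}\le n^{\eta m}$. By Lemma~\ref{lem:cumulant}\ref{it:cum-cost}, the cost is at most
\[
n^{(\lambda_*+2\eta)m+C_0}\le n^{C_0+3}\,u^{-2(\lambda_*+2\eta)/(1-\eta/2)} . \qedhere
\]
\end{proof}

\section{Contraction of tensor networks with small excess}\label{sec:networks}

A \emph{tensor network} is a finite multigraph, possibly with loops, whose nodes carry tensors and whose edges carry $n\times n$ matrices. The entries lie in a commutative ring, and the order of each tensor is the degree of its node. The \emph{value} of the network is obtained by assigning an index in $[n]$ to every half-edge, multiplying the corresponding entries of all tensors and matrices, and summing over the assignments. A node is \emph{diagonal} if its tensor equals $1$ when all indices agree and $0$ otherwise.

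We use the following theorem of Fomin and H{\o}ie~\cite{FH06}. For every $\eta>0$, each sufficiently large graph with $V$ vertices and maximum degree at most $3$ has pathwidth at most $(1/6+\eta)V$.

\begin{lemma}\label{lem:network}
Let $\eta\in(0,1)$, $1\le m\le n$ and $q=\max(3,\pmax)$. Consider a tensor network whose degrees lie between $3$ and $q$ and satisfy $\sum(\deg-2)\le2m$. Its value can be computed with
\[
\cO\big((2m)!\,n^{C_0}+n^{(1/2+\eta)m+C_0}\big)
\]
elementary and ring operations. If all nodes are diagonal and of degree $3$, then $1/2$ may be replaced by $1/3$.
\end{lemma}

\begin{proof}
The value is a product over connected components, so we may assume that the network is connected. If it has $V$ nodes and $E$ edges, then $V\le2m$ and $E-V\le m$. We will process the nodes one at a time. An optimal order can be found by trying all $V!$ orders, so it is enough to show that a good one exists.

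Suppose first that all nodes are diagonal and of degree $3$. The value is then a sum, over one index per node, of a product of factors on the edges. The underlying simple graph has pathwidth at most $(1/3+\eta)m+C_0$ by the theorem above. Equivalently, there is an order in which at most this many processed nodes have an unprocessed neighbour at any time. We store the partial sum as a function of the indices of these nodes. Each step then costs $\cO(n^{(1/3+\eta)m+C_0})$.

In the general case, absorb each edge matrix into one of the adjacent tensors, at cost $\cO(n^{q+1})$ per edge. We store the partial sum as a function of the indices on the \emph{open} edges, which are those joining processed to unprocessed nodes. If at most $w$ edges are open at any time, each step costs $\cO(n^{w+q})$. It remains to find an order with $w\le(1/2+\eta)m+C_0$.

Fix a large integer $J$ and a rooted spanning tree. Repeatedly remove a minimal rooted subtree with at least $J$ nodes, and keep the remainder as a last part. This divides the nodes into at most $V/J+1$ connected parts, each with at most $qJ$ nodes. Each part meets at most $q^2J$ edges. The number $E'$ of edges between different parts satisfies
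\[
E'\le E-V+V/J+1\le(1+2/J)m+1 .
\]
Give the parts independent uniform labels in $\{1,\dots,J\}$. Let $N_j$ count the edges between different parts that have one end with label at most $j$ and the other with label at least $j$. Then $\E N_j\le(1/2+2/J)E'$. Each edge shares a part with at most $2q^2J$ edges, so $\operatorname{Var}N_j\le2q^2JE'$. By Chebyshev's inequality and a union bound, some labelling satisfies
\[
N_j\le(1/2+2/J)E'+2qJ\sqrt{E'}\qquad\text{for all }j .
\]
Process the parts in order of their labels, finishing each part before starting the next. While a part with label $j$ is being processed, at most $N_j+q^2J$ edges are open. Since $2qJ\sqrt{E'}\le E'/J+q^2J^3$, choosing $J$ large in terms of $\eta$ gives the required bound on $w$.
\end{proof}

\end{document}
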